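\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\rr{\mathbb R}
\def\hh{\mathbb H}
\def\sph{\mathbb S}
\def\X{\mathcal X}
\def\p{\partial}
\def\n{\nabla}
\def\e{\varepsilon}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Inequalities outside convex sets in hyperbolic space]{Isoperimetric and Minkowski inequalities outside convex sets in hyperbolic space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp quermassintegral inequalities for free boundary hypersurfaces supported on an arbitrary convex set in $\hh^{n+1}$. In every dimension $n\ge2$, a region outside a convex set has at least the relative perimeter of a geodesic half-ball of the same volume. For $n\ge4$, a weakly two-convex free boundary hypersurface outside a convex set has at least the total mean curvature of a geodesic hemisphere of the same area. The hypersurface need not be convex or star-shaped, and the support need not be umbilical. Both results follow from a sharp inequality for conformal metrics on the sphere at infinity, which we obtain by applying a reflection argument to a fully nonlinear equation for the Gauss--Bonnet--Chern integrand.
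\end{abstract}

\maketitle

\section{Introduction}

The isoperimetric and Minkowski inequalities are the first two members of the Alexandrov--Fenchel family. This paper proves their relative versions in the exterior of a general convex subset of hyperbolic space. For a bounded smooth domain $\Omega\subset\hh^{n+1}$, the quermassintegrals involved are
\[
W_0=|\Omega|,\qquad W_1=\frac{|\p\Omega|}{n+1},\qquad
W_2=\frac1{n+1}\Big(\int_{\p\Omega}H_1\,dA-|\Omega|\Big).
\]
Here $H_j$ is the normalized $j$-th elementary symmetric function of the principal curvatures $\kappa_1,\dots,\kappa_n$. We write $H=nH_1$ and $\omega_n=|\sph^n|$.

For closed hypersurfaces, Wang--Xia \cite{WX} showed that geodesic balls minimize $W_k$ at fixed $W_l$, $l<k$, among horo-convex domains. Wei--Zhang \cite{WZ} have recently extended this to all convex bodies. A stronger form of the Minkowski inequality, proposed by Santal\'o for surfaces, compares $\int H_1$ with the area and has no volume term. Ge--Wang--Wu \cite[Theorem 6.1]{GWW} proved it under horo-convexity. It fails for large convex surfaces in $\hh^3$, by an example of Naveira--Solanes; see \cite{Nat,Hong}.

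For hypersurfaces with free or capillary boundary, quermassintegral inequalities were obtained in the Euclidean ball by Scheuer--Wang--Xia \cite{SWX} and Pan--Scheuer \cite{PS}, in the half-space by Wang--Weng--Xia \cite{WWX}, and in a horoball by Guo--Weng \cite{GW}, whose paper is our starting point. These works use locally constrained flows built from a conformal Killing field tangent to the support. The support is umbilical, and the hypersurface satisfies a convexity assumption.

For general supports, the basic result concerns the exterior of a convex set in Euclidean space.

\medskip
\noindent{\bf Theorem} (Choe--Ghomi--Ritor\'e \cite{CGR2})
{\it A bounded region outside a convex subset of $\rr^{n+1}$ has at least the relative perimeter of a half-ball of the same volume.}
\medskip

Its proof rests on the fact that the Gauss image of a free boundary hypersurface covers at least half of the sphere \cite{CGR1}. Liu--Wang--Weng \cite{LWW} extended the theorem to minimal submanifolds, and Fusco--Julin--Morini--Pratelli \cite{FJMP} to the capillary energy. In Cartan--Hadamard three-manifolds, Choe--Ritor\'e \cite{CR} proved the sharp comparison with half-balls of the model space, and Choe \cite{Choe} obtained the Euclidean comparison in dimension four. The Euclidean comparison in all dimensions can be deduced from the recent filling inequality in CAT(0) spaces \cite{OAI}, by gluing two copies of the manifold along the convex set. That argument does not give the hyperbolic profile. To our knowledge, the sharp inequality in $\hh^{n+1}$ was not known for $n\ge3$, and no sharp Minkowski inequality was known for general convex supports.

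Our first result is the hyperbolic Choe--Ghomi--Ritor\'e inequality. Let $B_r$ be a geodesic ball of radius $r$.

\begin{theorem}\label{thm-iso}
Let $n\ge2$ and let $K\subset\hh^{n+1}$ be a nonempty closed convex set. If $E\subset\hh^{n+1}\setminus K$ is a bounded set of finite perimeter with $|E|=\frac12|B_r|$, then
\[
P(E;\hh^{n+1}\setminus K)\ge\tfrac12|\p B_r|.
\]
\end{theorem}

Equality holds for a half-ball resting on a totally geodesic part of $\p K$.

\begin{defn}
Let $K$ be a closed convex set with smooth boundary. A free boundary hypersurface outside $K$ is a smooth, compact, connected, embedded hypersurface $\Sigma$ with $\Sigma\cap K=\p\Sigma\ne\emptyset$ which meets $\p K$ orthogonally and, together with a part of $\p K$, bounds a bounded open set $\widehat\Sigma\subset\hh^{n+1}\setminus K$. Its unit normal $\nu$ points out of $\widehat\Sigma$.
\end{defn}

Our second result is the Minkowski inequality, in the strong form without volume term. Its curvature hypothesis is
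\begin{equation}\label{hyp}
|\kappa_i|\le H,\qquad 1\le i\le n.
\end{equation}
Every weakly two-convex hypersurface, that is, one with $H_1\ge0$ and $H_2\ge0$, satisfies \eqref{hyp}.

\begin{theorem}\label{thm-mink}
Let $n\ge4$ and let $\Sigma$ be a free boundary hypersurface outside a convex set $K\subset\hh^{n+1}$. If $\Sigma$ satisfies \eqref{hyp}, then
\begin{equation}\label{mink}
\Big(\int_\Sigma H_1\,dA\Big)^2\ge|\Sigma|^2+\Big(\frac{\omega_n}2\Big)^{\frac2n}|\Sigma|^{2-\frac2n}.
\end{equation}
Equality holds if and only if $\Sigma$ is a geodesic hemisphere.
\end{theorem}

Define $W_0,W_1,W_2$ for $\widehat\Sigma$ by the formulae above, with $\Sigma$ in place of $\p\Omega$, and let $f_k(r)=\frac12W_k(B_r)$. Theorems \ref{thm-iso} and \ref{thm-mink} give the following.

\begin{corollary}
Under the assumptions of Theorem \ref{thm-mink}, for $0\le l<k\le2$,
\[
W_k(\widehat\Sigma)\ge(f_k\circ f_l^{-1})\big(W_l(\widehat\Sigma)\big).
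\]
\end{corollary}

Along the way we prove a Willmore type inequality with no curvature hypothesis.

\begin{theorem}\label{thm-will}
Let $n\ge2$. Every free boundary hypersurface $\Sigma$ outside a convex set in $\hh^{n+1}$ satisfies
\[
\int_{\{H_1>1\}}(H_1^2-1)^{n/2}\,dA\ge\frac{\omega_n}2.
\]
Equality holds if and only if $\Sigma$ is a geodesic hemisphere.
\end{theorem}

\begin{remark}\
\begin{itemize}
\item[(a)] Inequality \eqref{mink} is false for $n=2$, as one sees by cutting the Naveira--Solanes example in half. We make no claim about it for $n=3$.
\item[(b)] We do not treat other contact angles, or the quermassintegrals $W_k$ with $k\ge3$.
\end{itemize}
\end{remark}

The main difficulty is that the sphere at infinity carries no invariant finite measure, so ``half of the directions'' has no meaning. We replace the measure of the Gauss image by the Gauss--Bonnet--Chern measure of a conformal metric at infinity. We construct the metric by solving a fully nonlinear equation whose data are monotone under reflection in each tangent hyperplane of $K$. The maximum principle then shows that, in the limit, the boundary points absorb at most half of the total mass. This gives Theorem \ref{thm-key}.

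Theorem \ref{thm-iso} follows from it by the variational scheme of Almgren \cite{Alm} and Kleiner \cite{Kl}. For Theorem \ref{thm-mink} we use the ABP method of Cabr\'e \cite{Cab} and Brendle \cite{Br}, which was brought to the exterior of convex sets in \cite{LWW,FJMP}. The usual linear Neumann problem is replaced by a quasilinear one adapted to \eqref{hyp}.

\medskip
\noindent\textit{Outline of the paper.} Section \ref{sec2} collects the algebraic inequalities and relates hypersurfaces to conformal metrics. Section \ref{sec3} proves the conformal inequality. Section \ref{sec4} derives curvature estimates on contact sets, and Section \ref{sec5} proves Theorems \ref{thm-will}, \ref{thm-iso} and \ref{thm-mink}.

\section{Preliminaries}\label{sec2}

We use the hyperboloid model $\hh^{n+1}\subset\rr^{n+1,1}$, with inner product $\<\cdot,\cdot\>$ and Levi-Civita connection $\bar\n$. The second fundamental form of a hypersurface is $h(X,Y)=\<\bar\n_X\nu,Y\>$. Until Section \ref{sec5}, $K$ has smooth boundary and contains the origin $(1,0,\dots,0)$. For $z\in\p K$, let $N_z$ be the unit normal pointing out of $K$. Convexity means that
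\begin{equation}\label{convex}
\<y,N_z\>\le0\qquad\text{for all }y\in K.
\end{equation}

\subsection{Algebraic inequalities}

For a symmetric $m\times m$ matrix $S$ and $1\le j\le m/2$, put
\[
\Psi_j(S)=H_j(S)^{m/(2j)}\quad\text{if }S\in\Gamma_j,\qquad \Psi_j(S)=0\quad\text{otherwise},
\]
where $\Gamma_j=\{H_1>0,\dots,H_j>0\}$ is the G{\aa}rding cone. The function $\Psi_j$ is continuous and nondecreasing, and $\Psi_k\le\Psi_j$ for $j\le k$. Recall that $H_j^{1/j}$ is concave on $\Gamma_j$, and that the restriction of $S\in\Gamma_j$ to a hyperplane lies in $\Gamma_{j-1}$.

For a symmetric $n\times n$ matrix $B>-I$, put
\[
q(B)=I-2(I+B)^{-1},\qquad \Theta_j(B)=\Psi_j(q(B))\det(I+B).
\]
Extended by zero, $\Theta_j$ is continuous on all symmetric matrices.

\begin{lemma}\label{alg1}
Suppose $\Theta_1(B)>0$. Then $H_1(B)>1$ and $\Theta_1(B)\le(H_1(B)^2-1)^{n/2}$, with equality only if $B$ is a multiple of $I$. Moreover,
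\begin{equation}\label{expand}
\det(\cosh t\,I+\sinh t\,B)\ge e^{nt}\qquad\text{for }t\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Jensen's inequality gives $H_1(q(B))\le\frac{H_1(B)-1}{H_1(B)+1}$ and $\det(I+B)\le(H_1(B)+1)^n$. This proves the first assertion. If $q_i<1$ are the eigenvalues of $q(B)$, the determinant in \eqref{expand} equals $e^{nt}\prod_i\frac{1-e^{-2t}q_i}{1-q_i}$. The logarithm of each factor is a convex nondecreasing function of $q_i$ that vanishes at $0$. Since $\sum q_i>0$, \eqref{expand} follows.
\end{proof}

The next lemma is the source of the restriction $n\ge4$.

\begin{lemma}\label{alg2}
Let $n\ge4$, $0<b\le1$, $a\ge w\ge b$ and $a\ge3/(2+b)$. If $\Theta_2(B)>0$ and
$a\sum_{i<n}B_{ii}+wB_{nn}\le nc$, then $c>1$ and
\[
b\,\Theta_2(B)\le\frac{1+b}2\Big(c^2-1-\frac{(1-b)^2}6\Big)^{n/2}.
\]
\end{lemma}

\begin{proof}
The map $q$ is matrix concave, so $\log\Theta_2$ is concave on the convex set $\{\Theta_2>0\}$. Averaging over $O(n-1)\times O(1)$, we may assume $B=\operatorname{diag}(x,\dots,x,x_n)$. If $x_n<x$, averaging over $O(n)$ does not increase the weighted trace, because $a\ge w$. So we may assume $x_n\ge x$. Since $q(B)\in\Gamma_2$, we have $x>1$. Put
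\[
p=x+1,\quad D=x^2-1,\quad y=\frac{x_n+1}p\ge1,\quad d=1-b,\quad
\varrho=\frac{1+b}2,\quad \theta=1-\frac4n,\quad z=\frac{b(y-1)}n.
\]
As $a\ge1+d/3+d^2/9$, the hypothesis gives $c\ge c_1+d^2/12$, where $c_1=(1+\theta d/3)x+zp>1$. Using $xp=D+p\le2x^2$, we obtain
\begin{equation}\label{alg-lower}
c^2-1-\frac{d^2}6\ge c_1^2-1\ge D+\Big(\frac{\theta d}3+2z\Big)(D+p).
\end{equation}

A direct computation gives
\[
\Theta_2(B)^{4/n}=y^{4/n}D\Big(D+\frac4np\Big(1-\frac1y\Big)\Big).
\]
Since $n\ge4$, we have $(by/\varrho)^{4/n}\le U/\varrho$, where
$U=\theta\varrho+\frac4nby=\varrho-\frac{2d}n+4z$.
By the arithmetic--geometric mean inequality,
\begin{equation}\label{alg-upper}
\Big(\frac{b\,\Theta_2(B)}\varrho\Big)^{2/n}\le\frac12\Big(\frac1\varrho+U\Big)D+\frac2nU\Big(1-\frac1y\Big)p.
\end{equation}
Now $\varrho^{-1}+\varrho=2+d^2/(4\varrho)\le2+d/2$, so the coefficient of $D$ is at most $1+\theta d/4+2z$. Also $\varrho=b+d/2$ gives $U(1-1/y)\le b(y-1)+\theta d/2$, so the coefficient of $p$ is at most $2z+\theta d/n$. Comparing \eqref{alg-upper} with \eqref{alg-lower} proves the lemma.
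\end{proof}

\subsection{Conformal metrics on the sphere}

We identify $\eta\in\sph^m$ with the null vector $(1,\eta)\in\rr^{m+1,1}$, and a positive function $F$ on $\sph^m$ with its extension of degree one to the future light cone. Twice the Schouten tensor of the metric $F^{-2}g_{\sph^m}$ is
\[
S[F]=\frac{2\n^2F}F+\Big(1-\frac{|\n F|^2}{F^2}\Big)g_{\sph^m}.
\]
If $L=(1,\eta)/F$ and $L^*$ is the null field with $\<L,L^*\>=-2$ and $\<dL,L^*\>=0$, then
\begin{equation}\label{schouten}
\<dL,dL\>=F^{-2}g_{\sph^m},\qquad S[F]=-\<dL^*,dL\>.
\end{equation}
We use three standard facts.
\begin{itemize}
\item[(S1)] The measure $\Psi_j(S[F])\,d\eta$ is unchanged if it is computed with any conformal metric in place of $g_{\sph^m}$. In particular, it is natural under Lorentz transformations.
\item[(S2)] At a local maximum of $F/F'$ one has $S[F]\le S[F']$.
\item[(S3)] If $m=2k$, then $\int_{\sph^m}H_k(S[F])\,d\eta=\omega_m$ for every smooth $F>0$. This is the Gauss--Bonnet--Chern formula for conformally flat metrics; see \cite{Via}.
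\end{itemize}
If $F$ is semiconcave, $S[F]$ is defined almost everywhere and is bounded above. Hence $\Psi_j(S[F])$ is bounded.

\subsection{Contact elements}

Let $\phi_\eta(x)=\log(-\<x,\eta\>)$ be the Busemann function of $\eta\in\sph^n$. The unit vector $\xi=-\bar\n\phi_\eta(x)$ points towards $\eta$, and
\[
x+\xi=e^{-\phi_\eta(x)}(1,\eta),\qquad \bar\n^2\phi_\eta=\bar g-d\phi_\eta\otimes d\phi_\eta.
\]
For a continuous function $v$ on a compact set $E\subset\hh^{n+1}$, define
\begin{equation}\label{def-f}
f(\eta)=\min_{x\in E}e^{v(x)+\phi_\eta(x)}.
\end{equation}
This is a minimum of affine functions of $\eta$, so it is semiconcave. If the minimum is attained at $x$, we call $(x,\xi)$ a \emph{contact element} for $\eta$, and $t\mapsto\exp_x(t\xi)$, $t\ge0$, its \emph{ray}.

Let $\Sigma\subset E$ be an oriented hypersurface without boundary. Assume that $\Sigma$ and $v|_\Sigma$ are of class $W^{2,p}_{\rm loc}$ with $p>n$. A contact element with $x\in\Sigma$ has the form
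\[
\xi=\xi^\pm=\n v\pm b\nu,\qquad b=\sqrt{1-|\n v|^2}.
\]
We call it \emph{tangential} if $b=0$, and otherwise \emph{outward} or \emph{inward} according to the sign. Where $b>0$, the orthogonal projection $\pi:T_x\Sigma\to\xi^\perp$ has Jacobian $b$. Define $B=B^\pm$ on $\xi^\perp$ by $B\pi X=\bar\n_X\xi$. It is symmetric, because
\begin{equation}\label{def-B}
\<B^\pm\pi X,\pi Y\>=(\n^2v\pm bh)(X,Y).
\end{equation}
At a contact element, the second derivative test gives $I+B\ge0$.

The following is a form of the correspondence between hypersurfaces and conformal metrics in \cite{Ep,EGM}.

\begin{lemma}\label{area}
Let $O\subset\sph^n$ and $G^\pm\subset\Sigma$ be Borel sets such that $(x,\xi^\pm)$ is a non-tangential contact element for each $x\in G^\pm$. Suppose that almost every $\eta\in O$ has one of these as a contact element. Then
\[
\int_O\Psi_j(S[f])\,d\eta\le\sum_\pm\int_{G^\pm}b\,\Theta_j(B^\pm)\,dA.
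\]
\end{lemma}

\begin{proof}
Let $\Phi(x)\in\sph^n$ be the endpoint of the geodesic with initial vector $\xi^\pm(x)$. The map $\Phi$ is in $W^{1,p}_{\rm loc}$ on $\{b>0\}$, so it is differentiable almost everywhere and satisfies the area formula. It therefore suffices to show
\[
\Psi_j(S[f])(\Phi(x))\,|\operatorname{Jac}\Phi(x)|\le b\,\Theta_j(B)
\]
at points $x\in G^\pm$ where $\Sigma$ and $v$ are twice differentiable, $d\Phi$ is invertible, and $f$ is twice differentiable at $\eta=\Phi(x)$.

Replace $\Sigma$ and $v$ near $x$ by smooth data with the same $2$-jets, and put $L=e^{-v}(x+\xi)$ and $L^*=e^v(x-\xi)$. Since $dv(X)=\<\xi,X\>$,
\[
dL=e^{-v}(I+B)\pi,\qquad dL^*=e^v(I-B)\pi.
\]
Near $\eta$, write $L=(1,\eta')/\hat f(\eta')$. Then $\hat f(\eta)=f(\eta)$, and \eqref{def-f} gives $f(\eta')\le\hat f(\eta')+o(|\eta'-\eta|^2)$. Thus $S[f]\le S[\hat f]$ at $\eta$. By \eqref{schouten}, the metric $\hat f^{-2}g_{\sph^n}$ has volume element $e^{-nv}b\det(I+B)\,dA$, and the eigenvalues of $S[\hat f]$ in this metric are those of $e^{2v}q(B)$. The claim follows from (S1).
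\end{proof}

\section{A conformal inequality outside a convex set}\label{sec3}

For a unit spacelike vector $N$, let $R_N\eta=\eta-2\<\eta,N\>N$ and $\sph^\pm_N=\{\eta:\pm\<\eta,N\>\ge0\}$. For a compact set $\X\subset\p K\times\rr$, put
\[
\ell_{z,t}(\eta)=-e^t\<z,\eta\>,\qquad \ell_\X=\min_{(z,t)\in\X}\ell_{z,t},
\]
with $\ell_\emptyset=+\infty$. The goal of this section is the following theorem.

\begin{theorem}\label{thm-key}
Let $n\ge2$ and $1\le j\le n/2$. Let $f>0$ be semiconcave on $\sph^n$, and assume that
\begin{equation}\label{key-hyp}
f<\ell_{z,t}\quad\text{on }\sph^+_{N_z}\qquad\text{for every }(z,t)\in\X.
\end{equation}
Then
\[
\int_{\{f<\ell_\X\}}\Psi_j(S[f])\,d\eta\ge\frac{\omega_n}2.
\]
\end{theorem}

We may assume $\X\ne\emptyset$, by adding a point with large $t$. We may also assume that $f$ is smooth. Indeed, by compactness \eqref{key-hyp} holds for $(1+\e)f$ if $\e>0$ is small. Mollify $(1+\e)f$ in charts. The resulting functions $f_i$ converge uniformly, their Hessians are uniformly bounded above, and $S[f_i]\to S[f]$ almost everywhere. For large $i$ they satisfy \eqref{key-hyp} and $\{f_i<\ell_\X\}\subset\{f<\ell_\X\}$. Dominated convergence then gives the general case.

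\subsection{A fully nonlinear equation}

Equations of the next type are well known in conformal geometry; see \cite{GV}. On the sphere there is a short proof.

\begin{lemma}\label{solve}
Let $m=2k$, $\beta>0$ and $0<\rho\in C^\infty(\sph^m)$. There is a smooth $F>0$ with
\begin{equation}\label{pde}
S[F]\in\Gamma_k,\qquad H_k(S[F])=\rho F^\beta.
\end{equation}
\end{lemma}

\begin{proof}
We use the continuity method along $\rho^s$, $0\le s\le1$, starting from $F=1$. In terms of $\log F$, the linearized operator is elliptic with negative zeroth-order coefficient, so it is invertible. It remains to prove a priori estimates.

At a maximum of $F$ we have $\rho F^\beta\le1$, and at a minimum $\rho F^\beta\ge1$. This bounds $|\log F|$. Next write the equation as
\[
\mathcal G[F]:=H_k(FS[F])^{1/k}=\varphi F^{1+\gamma},\qquad \varphi=\rho^{1/k},\quad\gamma=\beta/k.
\]
Since $|\n F|^2/F$ is convex in $(F,\n F)$, the operator $\mathcal G$ is concave and homogeneous of degree one in the $2$-jet of $F$. It also commutes with rotations. Hence its linearization $\mathcal L$ at $F$ satisfies, for each Killing field $Z$ with $|Z|\le1$,
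\[
\mathcal LF=\varphi F^{1+\gamma},\qquad \mathcal L(ZF)=Z(\varphi F^{1+\gamma}),\qquad \mathcal L(Z^2F)\ge Z^2(\varphi F^{1+\gamma}).
\]
Where a quotient $w/F$ attains its maximum $M$, we have $\mathcal Lw\le M\varphi F^{1+\gamma}$. For $w=ZF$ this gives $\gamma M\le\max|\n\log\varphi|$. For $w=Z^2F$ it then gives $\gamma M\le C$. Every great circle is an orbit of such a field, so $|\n F|\le C$ and $\n^2F\le C$. As $\tr S[F]>0$, we get $|\n^2F|\le C$. The equation is now uniformly elliptic and concave, and the Evans--Krylov and Schauder estimates finish the proof.
\end{proof}

\subsection{Even dimensions}

We prove a slightly more general statement, which is needed for odd $n$. The use of a large exponent $\beta$ to approximate an obstacle problem is borrowed from Berman \cite{Ber}.

\begin{prop}\label{even}
Let $m=2k$. For $a\in\X$, let $\ell_a>0$ be a smooth function on $\sph^m$ and $N_a$ a unit spacelike vector, both depending in a Lipschitz way on $a$. Assume that, for all $a,a'\in\X$,
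\begin{equation}\label{reflect}
\ell_a\circ R_{N_a}=\ell_a,\qquad \ell_{a'}\circ R_{N_a}\le\ell_{a'}\quad\text{on }\sph^+_{N_a}.
\end{equation}
If $f>0$ is semiconcave and $f<\ell_a$ on $\sph^+_{N_a}$ for every $a$, then, with $\ell_\X=\min_a\ell_a$,
\[
\int_{\{f<\ell_\X\}}\Psi_k(S[f])\,d\eta\ge\frac{\omega_m}2.
\]
\end{prop}

\begin{proof}
As above, we may assume that $f$ is smooth. There is $\e>0$ such that $f\le(1-\e)\ell_a$ on $\sph^+_{N_a}$ for all $a$. For $\beta\ge1$, choose $\X_\beta\subset\X$ with at most $C\beta^{n+1}$ elements and $\ell_{\X_\beta}\le e^{1/\beta}\ell_\X$. Put
\[
\rho_1=\Lambda\sum_{a\in\X_\beta}\ell_a^{-\beta-m}.
\]
At a point where $f\ge e^{-1/\beta}\ell_\X$, some $a\in\X_\beta$ has $(f/\ell_a)^\beta\ge e^{-2}$. So we can fix $\Lambda>0$, independent of $\beta$, such that $\rho_1f^\beta\ge\Psi_k(S[f])$ at all these points. The closure of the remaining set is contained in $\{f<\ell_\X\}$. Hence there is a smooth $\chi\ge0$ with
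\begin{equation}\label{chi}
\rho_1f^\beta+\chi\ge\Psi_k(S[f])\ \text{ on }\sph^m,\qquad
\int_{\sph^m}\chi\le\int_{\{f<\ell_\X\}}\Psi_k(S[f])+\frac1\beta.
\end{equation}
Let $F_1$ and $F_2$ solve \eqref{pde} with $\rho_1$ and $\rho_2=\rho_1+\chi f^{-\beta}$, respectively.

\emph{Step 1: $F_2\le F_1$ and $F_2\le f$.}
At a maximum of $F_2/F_1$, (S2) gives $\rho_2F_2^\beta\le\rho_1F_1^\beta$. At a maximum of $F_2/f$, (S2) and \eqref{chi} give $\rho_2F_2^\beta\le\Psi_k(S[f])\le\rho_2f^\beta$. Thus both maxima are at most $1$.

\emph{Step 2: reflection.}
Fix $a\in\X_\beta$, and write $R=R_{N_a}$ and $\sph^\pm=\sph^\pm_{N_a}$. Regard $\rho_1$ as homogeneous of degree $-\beta-m$ on the light cone. By (S1), $F_1\circ R$ solves \eqref{pde} with $\rho_1\circ R$. By \eqref{reflect}, $\rho_1\circ R\ge\rho_1$ on $\sph^+$. Moreover $F_1\circ R=F_1$ on $\p\sph^+$. The argument of Step 1 therefore gives $F_1\circ R\le F_1$ on $\sph^+$. Since $R$ preserves $\ell_a$ and the measure $\ell_a^{-m}d\eta$,
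\[
\int_{\sph^-}\ell_a^{-\beta-m}F_1^\beta
=\int_{\sph^+}\ell_a^{-\beta-m}(F_1\circ R)^\beta
\le\int_{\sph^+}\ell_a^{-\beta-m}F_1^\beta.
\]
Summing over $a$ and using (S3), we find
\begin{equation}\label{half}
\Lambda\sum_{a\in\X_\beta}\int_{\sph^-_{N_a}}\ell_a^{-\beta-m}F_1^\beta\le\frac12\int_{\sph^m}\rho_1F_1^\beta=\frac{\omega_m}2.
\end{equation}

\emph{Step 3: conclusion.}
Apply (S3) to $F_2$. In the term of index $a$, use $F_2\le F_1$ on $\sph^-_{N_a}$ and $F_2\le f\le(1-\e)\ell_a$ on $\sph^+_{N_a}$. By \eqref{half},
\[
\omega_m=\int_{\sph^m}\rho_2F_2^\beta\le\int_{\sph^m}\chi+\frac{\omega_m}2+C\beta^{n+1}(1-\e)^\beta.
\]
Let $\beta\to\infty$ and use \eqref{chi}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-key} for even $n$]
For $y,z\in\p K$,
\begin{equation}\label{refl-id}
-\<y,R_{N_z}\eta\>=-\<y,\eta\>+2\<\eta,N_z\>\<y,N_z\>.
\end{equation}
By \eqref{convex}, the functions $\ell_{z,t}$ satisfy \eqref{reflect}. Apply Proposition \ref{even} and use $\Psi_{n/2}\le\Psi_j$.
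\end{proof}

\subsection{Odd dimensions}

We add one dimension and concentrate the curvature near the equator.

\begin{proof}[Proof of Theorem \ref{thm-key} for $n=2k-1\ge3$]
Let $f$ be smooth, and put $O=\{f<\ell_\X\}$. Fix $\e>0$ such that $f_\e=(1+\e)f$ satisfies \eqref{key-hyp}. View $\rr^{n+1,1}$ as the subspace $\{\zeta_*=0\}$ of $\rr^{n+2,1}$, and write the points of $\sph^{n+1}$ as $\zeta=(1,\eta\cos\vartheta,\sin\vartheta)$. For $\lambda>0$ define
\[
\tilde\ell_{z,t}(\zeta)=\big(e^{2t}\<z,\zeta\>^2+\lambda\zeta_*^2\big)^{1/2},\qquad
\tilde f(\zeta)=\big(f_\e(\eta)^2\cos^2\vartheta+\lambda\sin^2\vartheta\big)^{1/2}.
\]
The function $\tilde f$ is $C^{1,1}$. By \eqref{refl-id}, the $\tilde\ell_{z,t}$ satisfy \eqref{reflect} with the same vectors $N_z$.

We check that $\tilde f<\tilde\ell_{z,t}$ where $\<\zeta,N_z\>\ge0$. This is clear at the poles. Elsewhere, $\<\zeta,N_z\>\ge0$ implies $\<\eta,N_z\>\ge0$, because the origin lies in $K$. Hence
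$-e^t\<z,\zeta\>\ge\ell_{z,t}(\eta)\cos\vartheta>f_\e(\eta)\cos\vartheta$. Proposition \ref{even} now gives
\begin{equation}\label{lifted}
\int_{\{\tilde f<\tilde\ell_\X\}}\Psi_k(S[\tilde f])\,d\zeta\ge\frac{\omega_{n+1}}2.
\end{equation}
Since $\e>0$, there is $\vartheta_0>0$, independent of $\lambda$, such that every point of $\{\tilde f<\tilde\ell_\X\}$ with $|\vartheta|\le\vartheta_0$ has $\eta\in O$.

By (S1), we may compute on the cylinder $g_c=g_{\sph^n}+ds^2$, where $\sinh s=\tan\vartheta$. Our metric is $e^{-2w}g_c$, where
\[
w=\tfrac12\log Q,\qquad Q=f_\e^2+y,\qquad y=\lambda\sinh^2s.
\]
Twice its Schouten tensor is
\[
S=g_{\sph^n}-ds^2+2\n^2w+2\,dw\otimes dw-|\n w|^2g_c.
\]
Let $S'$ be the restriction of $S$ to $T\sph^n$. The first and second derivatives of $w$ along $\sph^n$ are $O(1/Q)$, and $w_s^2=y(\lambda+y)/Q^2$. If $S\in\Gamma_k$, then $S'\in\Gamma_{k-1}$, so $\tr S'>0$. This forces $w_s^2\le1+C/Q$, that is, $y(\lambda-C)\le C$. For large $\lambda$, the integrand in \eqref{lifted} therefore vanishes unless $|s|\le C/\lambda$.

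Substitute $s=\tau f_\e(\eta)^2/\lambda$, with $\tau$ bounded, and let $\lambda\to\infty$. Uniformly in $(\eta,\tau)$,
\[
S'\to S[f]-\tau^2I,\qquad S_{ss}=\frac{2\lambda}{f_\e^2}+O(1),\qquad S_{si}=O(1).
\]
Since $\binom n{k-1}=\frac12\binom{n+1}k$, it follows that
\[
H_k(S)\,ds=\big(H_{k-1}(S[f]-\tau^2I)+o(1)\big)\,d\tau.
\]
In the limit only points with $S[f]-\tau^2I\in\overline\Gamma_{k-1}$ contribute. As $j\le k-1$, Maclaurin's inequality and the superadditivity of $H_j^{1/j}$ give at these points
\[
H_{k-1}(S[f]-\tau^2I)^{\frac1{k-1}}\le H_j(S[f]-\tau^2I)^{\frac1j}\le\Psi_j(S[f])^{\frac2n}-\tau^2.
\]
Thus \eqref{lifted} yields
\[
\frac{\omega_{n+1}}2\le\int_{-1}^1(1-\tau^2)^{\frac{n-1}2}d\tau\int_O\Psi_j(S[f])\,d\eta
=\frac{\omega_{n+1}}{\omega_n}\int_O\Psi_j(S[f])\,d\eta.\qedhere
\]
\end{proof}

\section{Curvature estimates on the contact set}\label{sec4}

\subsection{A total curvature estimate}

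The first estimate is stated so that it applies to possibly singular minimizers.

\begin{prop}\label{total}
Let $n\ge2$ and let $E\subset\hh^{n+1}\setminus\operatorname{int}K$ be nonempty and compact. Let $\Sigma$ be a relatively open part of $\p E\setminus K$ near which $E$ is a domain of class $W^{2,p}$, $p>n$. Assume that $\Sigma$ has finite area and bounded mean curvature, and that the following holds.
\begin{itemize}
\item[$(*)$] If a smooth function $\varphi$ without critical points attains its maximum over $E$ at $x$, then either $x\in\Sigma$, or $x\in\p K$ and $\<\bar\n\varphi,N_x\>\le0$.
\end{itemize}
Then $\int_\Sigma\Theta_1(h)\,dA\ge\omega_n/2$.
\end{prop}

\begin{proof}
The distance $d_K$ to $K$ is smooth on $\hh^{n+1}\setminus\operatorname{int}K$. For $0<\e<\frac12$, let $v=-\e d_K$, define $f$ by \eqref{def-f}, and put $\X=(E\cap\p K)\times\{0\}$. The function $\varphi=-v-\phi_\eta$ has gradient $\xi+\e\bar\n d_K\ne0$.

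If $z\in E\cap\p K$ and $\eta\in\sph^+_{N_z}$, then $\<\bar\n\varphi,N_z\>\ge\e$. By $(*)$, the minimum in \eqref{def-f} is not attained at $z$. This is \eqref{key-hyp}. If $f(\eta)<\ell_\X(\eta)$, every contact element for $\eta$ is based on $\Sigma$. It is outward, because $\nu$ is a positive multiple of $\bar\n\varphi$ there. Theorem \ref{thm-key} and Lemma \ref{area} give
\[
\frac{\omega_n}2\le\int_\Sigma b\,\Theta_1(B^+)\,dA.
\]
As $\e\to0$, $B^+\to h$ almost everywhere. Also $b^2\ge1-\e^2$ and $\Delta v+bH\le C$. By \eqref{def-B}, $\tr(I+B^+)\le C$ wherever $I+B^+>0$. The integrands are thus uniformly bounded, and we may pass to the limit.
\end{proof}

\subsection{A quasilinear Neumann problem}

For the rest of this section, $n\ge4$ and $\Sigma$ is a free boundary hypersurface satisfying \eqref{hyp}. Its outward conormal is $\mu=-N$.

For small $\delta>0$, choose a smooth odd function $\gamma$ on $\rr$ with $1\le\gamma'\le C(\delta)$ and $\gamma=\arcsin$ on $[0,\sqrt{1-\delta^4}]$. Put $Y(p)=\gamma(|p|)p/|p|$, and solve
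\begin{equation}\label{neumann}
\begin{cases}
\operatorname{div}Y(\n u)=nc_\delta-H&\text{in }\Sigma,\\
\<Y(\n u),\mu\>=\delta&\text{on }\p\Sigma,
\end{cases}
\qquad c_\delta=\frac{\int_\Sigma H\,dA+\delta|\p\Sigma|}{n|\Sigma|}.
\end{equation}
This is the Euler--Lagrange equation of a uniformly convex functional of quadratic growth, and the compatibility condition holds. It has a solution that is smooth up to the boundary \cite[Chapter 10]{LU}.

Let $b_0=\sqrt{1-|\n u|^2}$ where $|\n u|<1$, and $b_0=0$ elsewhere. Since
\[
\int_0^{b_0}\Big(\frac{b_0}{\sqrt{b_0^2-\sigma^2}}-1\Big)\frac{d\sigma}\sigma=\log2\qquad(b_0>0),
\]
Fubini's theorem provides $\sigma\in[\delta^2,\delta]$ such that $\{b_0=\sigma\}$ has measure zero and
\[
\int_{\{b_0>\sigma\}}\Big(\frac{b_0}{\sqrt{b_0^2-\sigma^2}}-1\Big)dA\le\frac{|\Sigma|}{\log(1/\delta)}.
\]
We use the notation of Section \ref{sec2} with $E=\Sigma$ and $v=u/\sqrt{1-\sigma^2}$. On $\{b_0>\sigma\}$ we have $(1-\sigma^2)b^2=b_0^2-\sigma^2$. Hence
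\begin{equation}\label{average}
0<b\le b_0,\qquad\int_{\{b_0>\sigma\}}\Big(\frac{b_0}b-1\Big)dA\le\frac{|\Sigma|}{\log(1/\delta)}.
\end{equation}
The points $\eta$ with a tangential contact element form a null set, since they lie in the image of $\{b_0=\sigma\}$ under a smooth map. Put
\[
\bar c=\frac{(1+\sigma)c_\delta}{\sqrt{1-\sigma^2}}.
\]

\begin{lemma}\label{pointwise}
On $\{b_0>\sigma\}$, for either sign,
\[
b\,\Theta_2(B^\pm)\le(\bar c^2-1)_+^{n/2}\,\frac{b_0}b\Big(\frac{1+b}2-\frac{(1-b)^2}{12(1+\bar c^2)}\Big).
\]
\end{lemma}

\begin{proof}
We may assume $\Theta_2(B^\pm)>0$. Write $\n u=\sin\alpha\,e_n$ in an orthonormal frame, so that $b_0=\cos\alpha$, and let $a=\alpha/\sin\alpha$. The differential of $Y$ at $\n u$ is $T=\operatorname{diag}(a,\dots,a,1/b_0)$. Since $0<ab_0\le1$, \eqref{hyp} gives
\[
|b_0\tr(Th)|=|ab_0H+(1-ab_0)h_{nn}|\le H.
\]
Use the orthonormal basis $e_1,\dots,e_{n-1},\pi e_n/b$ of $\xi^\perp$, and put $b'=b^2/b_0$. By \eqref{def-B} and \eqref{neumann},
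\[
a\sum_{i<n}B^\pm_{ii}+b'B^\pm_{nn}=\tr\big(T(\n^2v\pm bh)\big)
\le\frac{nc_\delta-H}{\sqrt{1-\sigma^2}}+H\le\frac{nc_\delta}{\sqrt{1-\sigma^2}}.
\]
We have $b'\le b$ and $b_0-b'=\sigma^2|\n v|^2/b_0\le\sigma$. The Cusa--Huygens inequality $\alpha/\sin\alpha\ge3/(2+\cos\alpha)$ therefore gives $(1+\sigma)a\ge3/(2+b')$. Apply Lemma \ref{alg2} with $(a,w,b,c)$ replaced by $((1+\sigma)a,(1+\sigma)b',b',\bar c)$. We obtain $\bar c>1$ and
\[
b\,\Theta_2(B^\pm)=\frac{b_0}b\,b'\,\Theta_2(B^\pm)\le\frac{b_0}b\,\frac{1+b}2\Big(\bar c^2-1-\frac{(1-b)^2}6\Big)^{n/2},
\]
which implies the claim.
\end{proof}

\subsection{Inward contact elements}

A point of $\Sigma$ may carry both an outward and an inward contact element. We pay for the inward one with the area of the place where its ray meets $\Sigma$ again. For this we must first discard the rays that run into $K$.

\begin{prop}\label{count}
There are Borel sets $G^\pm\subset\{b_0>\sigma\}$ and $G'\subset\Sigma\setminus(G^+\cup G^-)$ such that
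\begin{equation}\label{count-eq}
\frac{\omega_n}2\le\sum_\pm\int_{G^\pm}b\,\Theta_2(B^\pm)\,dA,\qquad |G'|\ge\int_{G^-}b\,e^{nt(x)}dA.
\end{equation}
Here $t(x)>0$ is the first time at which $\exp_x(t\xi^-)$ returns to $\Sigma$.
\end{prop}

\begin{proof}
The function $\bar v=\max_\eta(\log f(\eta)-\phi_\eta)$ is $1$-Lipschitz on $\hh^{n+1}$. We have $\bar v\le v$ on $\Sigma$, with equality at the base points of contact elements. Let $(x,\xi)$ be a contact element for $\eta$, and let $y=\exp_x(t\xi)$ with $t>0$. Then
\[
\log f(\eta)-\phi_\eta\le\bar v\le v(x)+\operatorname{dist}(x,\cdot),
\]
with equality throughout at $y$. Thus $\bar v$ is differentiable at $y$, and
\begin{equation}\label{unique}
\eta\text{ is the only point }\eta'\in\sph^n\text{ with }\bar v(y)=\log f(\eta')-\phi_{\eta'}(y).
\end{equation}

\emph{Step 1: the choice of directions.}
For $\e>0$, let $\X_\e$ consist of the following pairs:
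\begin{itemize}
\item $(z,v(z))$, where $z\in\p\Sigma$;
\item $(z,\bar v(z))$, where $z\in\p K\cap\p\widehat\Sigma$ lies on the ray of a contact element and the velocity $\xi$ of this ray at $z$ satisfies $\<\xi,N_z\>\le-\e$.
\end{itemize}
This set is compact, and it satisfies \eqref{key-hyp}. Indeed, $f\le\ell_{z,t}$ for all these pairs. If $(z,\xi)$ is a contact element with $z\in\p\Sigma$, then $\<\xi,\mu\>\ge\p_\mu v>0$ by \eqref{neumann}, so $\eta\notin\sph^+_{N_z}$. This settles pairs of the first kind. A pair of the second kind at which the ray starts is also of the first kind. For the other pairs, \eqref{unique} shows that $f=\ell_{z,t}$ only at the endpoint of the ray, which is not in $\sph^+_{N_z}$.

As $\e\downarrow0$, the sets $\{f<\ell_{\X_\e}\}$ decrease to a set $O$. By Theorem \ref{thm-key}, $\int_O\Psi_2(S[f])\ge\omega_n/2$. For $\eta\in O$, no contact element is based on $\p\Sigma$, and no contact ray enters $K$ transversally at a point of $\p\widehat\Sigma$.

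Let $G^+$ be the set of interior points of $\Sigma$ that carry an outward contact element. Let $G^-$ be the set of those that carry an inward contact element for some $\eta\in O$ which has no outward or tangential contact element. Lemma \ref{area} gives the first inequality in \eqref{count-eq}. It remains true after we remove from $G^-$ the points where $\Theta_2(B^-)=0$.

\emph{Step 2: the return map.}
The ray from $x\in G^-$ starts into the bounded set $\widehat\Sigma$. A geodesic can enter the interior of the convex set $K$ only transversally. By Step 1, the ray must therefore meet $\Sigma$ again. Let $x'$ be the first such point, and let $G'$ be the set of all these points.

Suppose that $x'$ carries a contact element. By \eqref{unique}, it is a contact element for the same $\eta$. Since the ray arrives from inside, this element is outward or tangential, which contradicts the definition of $G^-$. So $G'$ is disjoint from $G^+\cup G^-$. By \eqref{unique} again, $x'$ determines $\eta$ and hence $x$. Thus $x\mapsto x'$ is an injective Borel map.

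Consider $\Xi(x,t)=\exp_x(t\xi^-(x))$. For $x\in G^-$ and $t\ge0$, \eqref{expand} shows that its Jacobian is
\[
J=b\det(\cosh t\,I+\sinh t\,B^-)\ge b\,e^{nt}.
\]
So $\Xi$ is a local diffeomorphism near each $(x,t(x))$. The first component of a local inverse is constant along the rays, and its restriction to any hypersurface has Jacobian at most $1/J$. Cover $\{(x,t(x)):x\in G^-\}$ by countably many such neighborhoods. The area formula and injectivity give $\int_{G^-}J(x,t(x))\,dA\le|G'|$.
\end{proof}

\section{The isoperimetric and Minkowski inequalities}\label{sec5}

\subsection{Proof of Theorem \ref{thm-will}}

The closure of $\widehat\Sigma$ satisfies $(*)$, because $N_z$ lies in its tangent cone at each of its points $z\in\p K$. Proposition \ref{total} and Lemma \ref{alg1} give the inequality. Hemispheres attain equality.

Suppose equality holds. By Lemma \ref{alg1}, the nonempty open set $\{H_1>1\}$ is umbilical, so $H_1$ is locally constant on it. By connectedness, $\Sigma$ lies in a geodesic sphere, and it has half the area of that sphere. Let $z\in\p\Sigma$. By orthogonality, the hyperplane tangent to $\p K$ at $z$ passes through the center of the sphere. The open hemisphere on the side of $N_z$ meets $\Sigma$. It misses $K$, and hence $\p\Sigma$, so it is contained in $\Sigma$. Comparing areas shows that $\Sigma$ is its closure. \qed

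\subsection{Proof of Theorem \ref{thm-iso}}

Write $P(\cdot)=P(\,\cdot\,;\hh^{n+1}\setminus K)$, and define $\mathcal V$ by $\mathcal V(\frac12|\p B_r|)=\frac12|B_r|$. Then $\mathcal V'=\frac1n\tanh r$, so $\mathcal V$ is increasing and convex.

Suppose that $\mathcal V(P(E_0))<|E_0|$ for some bounded $E_0$. Intersecting $K$ with a large ball does not change $P(E_0)$. Next approximate $K$ from outside by smooth compact convex sets $K_i$, and replace $E_0$ by $E_0\setminus K_i$. The relative perimeter does not increase, and the volume converges. So we may assume that $K$ is smooth and compact.

Choose a ball $B_R$ with $K\cup E_0\Subset B_R$, and $\e>0$ such that
\[
\mathcal J(E)=\mathcal V(P(E))-(1-\e)|E|
\]
is negative at $E_0$. By compactness in $BV$, $\mathcal J$ has a minimizer $E$ among subsets of $B_R\setminus K$. It has $|E|>0$, hence $P(E)>0$. Define $r$ by $P(E)=\frac12\omega_n\sinh^nr$.

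Let $E'$ be any bounded set outside $K$. Convexity of $B_R$ gives $P(E'\cap B_R)\le P(E')$, so $\mathcal V(P(E))-\mathcal V(P(E'))\le|E\triangle E'|$. Since $\mathcal V$ is convex and $\mathcal V(0)=0$,
\[
P(E)\le P(E')+\Lambda|E\triangle E'|,\qquad\Lambda=\frac{P(E)}{\mathcal V(P(E))}.
\]
We use the standard theory of such $\Lambda$-minimizers; see \cite[Part III]{Mag} and, at $\p K$, \cite[Section 2]{DM}. It allows us to take $E$ closed and gives the following facts.
\begin{itemize}
\item At each point of $\p E\setminus K$, the set $E$ has a nontrivial blow-up that minimizes perimeter in $\rr^{n+1}$.
\item At each point of $E\cap\p K$, it has a blow-up of positive measure that minimizes relative perimeter in a half-space.
\item The points of $\p E\setminus K$ at which some blow-up is a half-space form an open $C^{1,\alpha}$ hypersurface $\Sigma$ with $|H|\le\Lambda$. In particular, $\Sigma$ is $W^{2,p}_{\rm loc}$ for all $p<\infty$.
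\end{itemize}
We also use that a nontrivial perimeter minimizer in $\rr^{n+1}$ contained in a half-space is itself a half-space \cite[Theorem 17.4]{Giu}.

We verify $(*)$. Let $\varphi$ attain its maximum over $E$ at $x$. If $x\notin\p K$, a blow-up at $x$ lies in a half-space, so $x\in\Sigma$. If $x\in\p K$, write $\bar\n\varphi=g'+g_NN_x$ with $g'\perp N_x$, and suppose $g_N>0$. The union of a blow-up and its mirror image is a perimeter minimizer of positive measure contained in
\[
\{y:\<g',y\>+g_N|\<N_x,y\>|\le0\}.
\]
This set is null if $g'=0$. Otherwise it lies in a half-space and contains none. Both cases are impossible, so $(*)$ holds.

Inward variations of $\Sigma$ are admissible for $\mathcal J$. They give $H_1\le(1-\e)\coth r$ almost everywhere on $\Sigma$. By Proposition \ref{total} and Lemma \ref{alg1},
\[
\frac{\omega_n}2\le\big((1-\e)^2\coth^2r-1\big)_+^{n/2}P(E)<\frac{P(E)}{\sinh^nr}=\frac{\omega_n}2.
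\]
This contradiction proves the theorem. \qed

\subsection{Proof of Theorem \ref{thm-mink}}

Let $c=|\Sigma|^{-1}\int_\Sigma H_1\,dA$. Then \eqref{mink} is equivalent to
\begin{equation}\label{mink2}
(c^2-1)_+^{n/2}|\Sigma|\ge\frac{\omega_n}2.
\end{equation}
Take the sets of Proposition \ref{count}, and put $G=G^+\cup G^-$. Since $b\le1$,
\[
\sum_\pm\int_{G^\pm}\frac{1+b}2\,dA\le|G|+\int_{G^-}b\,dA.
\]
Combining this with \eqref{count-eq}, Lemma \ref{pointwise} and \eqref{average}, we obtain
\begin{equation}\label{final}
\frac{\omega_n}2\le(\bar c^2-1)_+^{n/2}\Big(|\Sigma|-D_1-D_2-D_3+\frac{2|\Sigma|}{\log(1/\delta)}\Big),
\end{equation}
where
\[
D_1=|\Sigma\setminus(G\cup G')|,\qquad D_2=|G'|-\int_{G^-}b\,dA,\qquad D_3=\int_G\frac{(1-b)^2}{12(1+\bar c^2)}\,dA.
\]
These three terms are nonnegative. As $\delta\to0$ we have $\bar c\to c$, and \eqref{mink2} follows. Hemispheres attain equality.

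Suppose now that equality holds. Then \eqref{final} forces $D_1,D_2,D_3\to0$ as $\delta\to0$. Since $\Sigma$ is compact and embedded, $t(x)$ has a positive lower bound on $G^-\cap\{b\ge\frac12\}$, independent of $\delta$. By \eqref{count-eq},
\[
D_2\ge\int_{G^-}b\,(e^{nt(x)}-1)\,dA,
\]
so the measure of $G^-\cap\{b\ge\frac12\}$ tends to zero. Together with $D_3\to0$, this gives $|G^-|\to0$. Hence $|G'|\to0$ and $|\Sigma\setminus G|\to0$. Using $D_3\to0$ once more, we conclude that $\n u\to0$ in measure on $\Sigma$.

Normalize $u$ to have mean zero, and test \eqref{neumann} with $u$. The Poincar\'e and trace inequalities in $W^{1,1}(\Sigma)$ give
\[
\int_\Sigma|\n u|^2\le\int_\Sigma\gamma(|\n u|)|\n u|\le C\int_\Sigma|\n u|,
\]
with $C$ independent of $\delta$. Thus $\n u$ is bounded in $L^2$, so it tends to zero in $L^1$. The middle integral then tends to zero as well. Since $\gamma(s)\le2s+2s\gamma(s)$ for $s\ge0$, we get $Y(\n u)\to0$ in $L^1$. Passing to the limit in \eqref{neumann} gives $H_1\equiv c$. Equality in \eqref{mink2} is now equality in Theorem \ref{thm-will}, so $\Sigma$ is a geodesic hemisphere. \qed

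\end{document}
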